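\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fix}{fix}

\newtheorem{thm}{Theorem}
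\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\title{Arithmeticity of lattices acting on products of many trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quaternion algebras give irreducible lattices acting simply transitively on
products of arbitrarily many trees. We prove a converse. Consider an
irreducible lattice that acts freely, with a bounded number of orbits, on the
vertices of a product of regular trees, and whose projections have
boundary-$2$-transitive closures. If the valencies grow at most polynomially
and there are sufficiently many factors, then the lattice is an $S$-arithmetic
group derived from a quaternion algebra over a global field. We assume neither
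linearity nor residual finiteness. In particular, the simple lattices of Burger
and Mozes have no analogues in this range. We also show that, for bounded
valencies, the number of vertex orbits is at least exponential in the number of
factors.
\end{abstract}

\maketitle

\section{Introduction}

The Ramanujan Cayley graphs of Margulis \cite{Mar88} and
Lubotzky--Phillips--Sarnak \cite{LPS} come from groups of quaternions that act
simply transitively on a tree. Inverting several primes at once gives actions
on products of trees. In general, let $K$ be a global field and let $B/K$ be a
quaternion division algebra, totally definite if $K$ is a number field. Let $S$
be a nonempty finite set of finite places that split $B$, and let $\fO$ be an
order over the ring $\fo_S$ of $S$-integers. Then
\[
    \Gamma_{\fO,S}=\fO^\times/\fo_S^\times
\]
is a cocompact lattice on the product of the Bruhat--Tits trees of the groups
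$\PGL_2(K_\fp)$, $\fp\in S$. We call a lattice on a product of trees
\emph{quaternionic} if, for suitable identifications of the factors, it is
commensurable with some $\Gamma_{\fO,S}$.

Rungtanapirom, Stix, and Vdovina \cite{RSV} construct simply transitive
quaternionic lattices with arbitrarily many factors. Mendel and Yu
\cite[Theorem B]{MY} obtain such lattices from every totally definite maximal
order of class number one, with $S$ any finite set avoiding finitely many
exceptional primes. This paper asks whether quaternion algebras are the only
source of such actions.

We work in the setting of the normal subgroup theorem of Burger and Mozes. Let
$T_1,\dots,T_n$ be regular trees of finite valencies $d_1,\dots,d_n\geq3$, where
$n\geq2$. A subgroup $\Gamma\leq\prod_i\Aut(T_i)$ is an \emph{admissible lattice
of rank $n$} if
\begin{enumerate}[label=(\roman*)]
    \item $\Gamma$ acts freely on the vertices of $\prod_iT_i$, with finitely
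    many orbits;
    \item for each $i$, the closure of the image of $\Gamma$ in $\Aut(T_i)$ is
    $2$-transitive on $\partial T_i$;
    \item $\Gamma$ is irreducible: no subgroup of finite index is a direct
    product of two infinite groups.
\end{enumerate}
By strong approximation, the quaternionic lattices of \cite{RSV} and \cite{MY}
with at least two factors are admissible.

In rank two, admissible lattices can be far from arithmetic: Burger and Mozes
\cite{BMb} construct simple ones. In higher rank, the known admissible lattices
are arithmetic, and Caprace \cite[Section 4.12]{Cap} asks whether a lattice on
three or more trees can be simple. Radu \cite[Theorem VIII]{Rad} uses a computer
enumeration to exclude a class of simply transitive lattices on three
$6$-regular trees. Our main result proves arithmeticity when there are many
factors.

\begin{thmABC}\label{thm:main}
For all $h,d,A\geq1$ there exists $m_0$ with the following property. Let
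$\Gamma$ be an admissible lattice of rank $n\geq3$ with at most $h$ vertex
orbits and with valencies $d_1\leq\dots\leq d_n$. Suppose that $d_3\leq d$ and
that
\[
    d_m\leq m^A\qquad\text{for some $m$ with }m_0\leq m\leq n.
\]
Then $\Gamma$ is quaternionic. In particular, $\Gamma$ is residually finite and
each $d_i-1$ is a prime power.
\end{thmABC}

Taking the first $n$ eligible primes in the Mendel--Yu construction gives $h=1$
and $d_n=O(n\log n)$. These lattices satisfy the hypotheses for large $n$, so
Theorem~\ref{thm:main} is a converse to that construction. It takes a simpler
form for infinite towers.

\begin{thmABC}\label{thm:tower}
Let $\Gamma^{(2)}\leq\Gamma^{(3)}\leq\cdots$ be admissible lattices such that
$\Gamma^{(n)}$ acts simply transitively on the vertices of
$T_1\times\dots\times T_n$ and is the stabilizer in $\Gamma^{(n+1)}$ of a vertex
of $T_{n+1}$. If $\sum_n d_n^{-s}=\infty$ for some $s>0$, then every
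$\Gamma^{(n)}$ is quaternionic.
\end{thmABC}

The arithmeticity theorems of Burger--Mozes--Zimmer \cite{BMZ}, Monod
\cite{Mon05}, and Bader--Furman--Sauer \cite{BFS} start from a linear
representation of the lattice or from an algebraic factor. Caprace and Monod
\cite{CM12} prove arithmeticity for three or more factors, assuming that the
factors are Kac--Moody groups. Here the main task is to produce a linear
representation from the action on the trees alone.

We also consider trees of bounded valency. The simply transitive lattices of
\cite{RSV} have up to $q-1$ factors of valency $q+1$, and those of
\cite[Theorem C]{MY} have up to five factors of equal valency. Limits of this
kind hold for all admissible lattices.

\begin{thmABC}\label{thm:bounds}
Let $\Gamma$ be an admissible lattice of rank $n$ with $h$ vertex orbits and
with all valencies at most $d$.
\begin{enumerate}[label=(\alph*)]
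    \item We have $n\leq C_d\log(2h)$, where $C_d$ depends only on $d$.
    \item If $h=1$, then $n\leq Cd^{11}$, where $C$ is absolute.
\end{enumerate}
\end{thmABC}

Thus the rank attained in \cite{RSV} is optimal up to a power. Our results do
not settle Caprace's question for three trees. The constant $m_0$ is not
explicit, and the proof of Theorem~\ref{thm:main} uses the classification of
finite $2$-transitive groups.

The main new tool is a \emph{product formula} for fixed subtrees. Suppose that
$\gamma\in\Gamma$ is a word of length $\ell$ in the first three directions. In
all but $O(\ell)$ of the other directions, the centralizer of $\gamma$ is then
transitive on the vertices fixed by $\gamma$. The counting behind this fact is
modeled on the factorization of orbital integrals in the Eichler--Selberg trace
formula. We show that, in a direction whose local action is alternating or of
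large Lie rank, a short random word violates this transitivity with probability
bounded away from zero. Most local actions therefore have bounded rank, and
together they give a linear representation.

Section~\ref{sec:prelim} recalls the structure of admissible lattices.
Section~\ref{sec:product} proves the product formula and
Theorem~\ref{thm:bounds}. Section~\ref{sec:gap} proves the spectral estimate
that makes short random words equidistribute. Section~\ref{sec:local} applies it
to the local actions, and Section~\ref{sec:arith} proves
Theorems~\ref{thm:main} and~\ref{thm:tower}.

We end the introduction with the product formula in a familiar case. Let $S$ be
a finite set of primes congruent to $1$ modulo $4$, with $5\in S$. Let $\Gamma$
be the simply transitive lattice generated by the Lubotzky--Phillips--Sarnak
generators for the primes in $S$. Let $\gamma$ be the class of
\[
    (1+2i)^\ell=a+bi,
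\]
and let $p\in S\setminus\{5\}$. If $p\nmid b$, then the fixed subtree of
$\gamma$ at $p$ is a line, and a Gaussian prime of norm $p$ commutes with
$\gamma$ and translates this line by one step. If $p\mid b$, then the fixed
subtree is a tube around the line, which is not vertex-transitive. So the
product formula reflects the fact that $b$ has $O(\ell)$ prime factors.

\begin{nota}
The following notation is used throughout.
\begin{enumerate}
    \item We fix a base vertex $o_i\in T_i$. The \emph{parity} of a vertex of
    $T_i$ is the parity of its distance to $o_i$.
    \item For $S\subseteq\{1,\dots,n\}$, let $T_S=\prod_{i\in S}T_i$, and let
    $\Gamma_S\leq\Gamma$ be the subgroup fixing $o_j$ for all $j\notin S$. We
    abbreviate $\Gamma_{\{i\}}$ and $\Gamma_{\{i,j\}}$ to $\Gamma_i$ and
    $\Gamma_{ij}$.
    \item $G_i$ is the closure of the image of $\Gamma$ in $\Aut(T_i)$.
    \item $\fix_\Omega(\gamma)$ is the number of fixed points of $\gamma$ on a
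    finite set $\Omega$.
\end{enumerate}
\end{nota}

\section{Preliminaries}\label{sec:prelim}

In this section, we collect the facts about groups acting on trees that we
need. Our main references are Burger--Mozes \cite{BMa,BMb}.

\subsection{Boundary-\texorpdfstring{$2$}{2}-transitive groups}

For a locally compact group $G$, let $G^{(\infty)}$ be the intersection of its
open subgroups of finite index.

\begin{prop}[{\cite[Proposition 1.2.1, Lemma 3.1.1, Proposition 3.1.2]{BMa}}]
\label{prop:BM}
Let $G\leq\Aut(T)$ be closed and $2$-transitive on $\partial T$. Then each
vertex stabilizer is transitive on every sphere about that vertex. The group
$G^{(\infty)}$ is topologically simple, cocompact in $G$, and $2$-transitive on
$\partial T$. It lies in every nontrivial closed normal subgroup of $G$.
\end{prop}

In particular, $G^{(\infty)}$ is transitive on the non-backtracking paths of a
given length whose initial vertex has a given parity. We write
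$M_i=G_i^{(\infty)}$.

An infinite group is \emph{just-infinite} if its nontrivial normal subgroups
have finite index. By Proposition~\ref{prop:BM}, the normal subgroup theorem of
Bader and Shalom \cite[Theorem 1.1]{BS} has the following special case.

\begin{thm}\label{thm:NST}
A cocompact lattice with dense projections in a product of two closed
boundary-$2$-transitive groups is just-infinite.
\end{thm}

\subsection{Sublattices}

Let $\Gamma$ be admissible with $h$ vertex orbits. Each $\Gamma_S$ acts freely
on the vertices of $T_S$ with at most $h$ orbits. It is commensurated by
$\Gamma$, because it is a vertex stabilizer for an action on a connected,
locally finite complex. We will use that a group acting cocompactly on $T_i$
preserves no proper subtree and has trivial centralizer in $\Aut(T_i)$.

\begin{lem}\label{lem:structure}
Let $\#S\geq2$, and let $\Gamma'\leq\Gamma_S$ have finite index.
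\begin{enumerate}[label=(\alph*)]
    \item For $i\in S$, the closure of the image of $\Gamma'$ in $\Aut(T_i)$
    contains $M_i$.
    \item $\Gamma'$ is just-infinite.
\end{enumerate}
Consequently, $\Gamma'$ is an admissible lattice on $T_S$ with finite
abelianization, and $\Gamma$ acts faithfully on every $T_j$.
\end{lem}

\begin{proof}
We begin with an observation, valid for any nonempty $S$.
\begin{itemize}
    \item[$(*)$] A normal subgroup $N$ of $\Gamma'$ that contains a finite index
    subgroup of $\Gamma_i$ for every $i\in S$ has finite index in $\Gamma'$.
\end{itemize}
Indeed, the copies of $T_i$ in $T_S$ fall into finitely many $\Gamma'$-orbits,
and their stabilizers are commensurable with $\Gamma_i$. Their images in
$N\backslash T_S$ therefore have boundedly many vertices. Every vertex is
reached from the base vertex by moving in each direction in turn, so
$N\backslash T_S$ is finite.

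For $i\neq j$, write $i\sim j$ if $\Gamma_i$ has infinite image in $\Aut(T_j)$.
This relation is symmetric. For if $i\not\sim j$, then the kernel of
$\Gamma_{ij}\to\Aut(T_j)$ is a cocompact lattice on $T_i$. Its normalizer in
$\Aut(T_i)$ is discrete, so $\Gamma_j$, which fixes $o_i$, has finite image
there.

Suppose that $i\sim j$, and let $H$ be the closure of the image of
$\Gamma_{ij}$ in $\Aut(T_j)$. Then $H$ is non-discrete and cocompact. If
$H^{(\infty)}=1$, then $H$ is compactly generated and residually discrete, so it
has a compact open normal subgroup \cite[Corollary 4.1]{CM11}. The fixed subtree
of that subgroup is $H$-invariant, hence is all of $T_j$, and $H$ is discrete.
Thus $H^{(\infty)}\neq1$. Since $\Gamma$ commensurates $H$, it normalizes
$H^{(\infty)}$. So $H^{(\infty)}$ is normal in $G_j$ and contains $M_j$. This
proves (a) for $S=\{i,j\}$, and Theorem~\ref{thm:NST} gives (b) for this $S$.

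If $i\sim j\sim k$ with $i\neq k$, then the just-infinite group $\Gamma_{ij}$
has infinite image in $\Aut(T_k)$. It therefore acts faithfully on $T_k$, and
$i\sim k$. So the indices fall into equivalence classes. Suppose that a class
$I$ has nonempty complement $J$. By $(*)$, the kernels of the actions of
$\Gamma_I$ on $T_J$ and of $\Gamma_J$ on $T_I$ have finite index. Their direct
product acts cocompactly on $T_I\times T_J$, contrary to irreducibility. Hence
$i\sim j$ for all $i\neq j$, and (a) holds in general.

Finally, let $N$ be normal in $\Gamma'$, and let $g\in N$ act nontrivially on
$T_k$, where $k\in S$. Let $i\in S\setminus\{k\}$. For $\gamma$ in a finite
index subgroup of $\Gamma_{ik}$, we have $[g,\gamma]\in N\cap\Gamma_{ik}$. These
commutators are not all trivial, since $g$ cannot centralize a cocompact group
on $T_k$. Thus $N\cap\Gamma_{ik}$ has finite index in $\Gamma_{ik}$, and $(*)$
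gives (b).
\end{proof}

\subsection{Random words}

Let $\Delta$ be a group with a finite symmetric generating set $\Sigma$. A
\emph{random word of length $\ell$} is a product of $\ell$ independent letters,
each equal to $1$ with probability $1/2$ and otherwise uniform in $\Sigma$. On a
finite $\Delta$-set $\Omega$, the associated Markov operator has its eigenvalues
in $[0,1]$. Let $1-\lambda(\Omega)$ be the largest eigenvalue other than $1$,
with $\lambda(\Omega)=1$ if there is none. Taking traces gives
\begin{equation}\label{eq:mixing}
    0\leq\bE\fix_\Omega(\gamma)-\#(\Delta\backslash\Omega)
    \leq\#\Omega\cdot e^{-\lambda(\Omega)\ell}.
\end{equation}

\section{The product formula}\label{sec:product}

Let $\Gamma$ be admissible with at most $h$ vertex orbits, and let
$\gamma\in\Gamma_S$. For $j\notin S$, the fixed subtree $T_j^\gamma$ contains
$o_j$ and is preserved by the centralizer $Z(\gamma)$ of $\gamma$ in $\Gamma$.
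Let $c_j(\gamma)$ be the number of $Z(\gamma)$-orbits on its vertices. We call
$j$ \emph{singular} for $\gamma$ if $c_j(\gamma)\geq2$. Set
$\|\gamma\|=\max_{i\in S}\dist(o_i,\gamma o_i)$.

\begin{prop}[Product formula]\label{prop:product}
For every $\gamma\in\Gamma_S$,
\[
    \prod_{j\notin S}c_j(\gamma)\leq h\prod_{i\in S}(d_i+1)^{\|\gamma\|}.
\]
In particular, at most $\log_2h+\|\gamma\|\sum_{i\in S}\log_2(d_i+1)$ indices
are singular for $\gamma$.
\end{prop}

\begin{proof}
Let $Y$ be the set of vertices $y$ with $y_i=o_i$ for $i\in S$ and
$y_j\in T_j^\gamma$ for $j\notin S$. Since $Y$ is a product set, it meets at
least $\prod_jc_j(\gamma)$ orbits of $Z(\gamma)$.

Fix representatives for the $\Gamma$-orbits of vertices, and write $y=g_yr_y$
with $g_y\in\Gamma$ and $r_y$ a representative. The element
$g_y^{-1}\gamma g_y$ fixes the coordinates of $r_y$ outside $S$, and moves each
coordinate in $S$ by at most $\|\gamma\|$. Since the action is free, there are
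at most $h\prod_{i\in S}(d_i+1)^{\|\gamma\|}$ possibilities for the pair
$(r_y,g_y^{-1}\gamma g_y)$. If $y$ and $y'$ give the same pair, then
$g_{y'}g_y^{-1}$ lies in $Z(\gamma)$ and sends $y$ to $y'$.
\end{proof}

\begin{cor}\label{cor:bounded}
The number of indices $j$ with $d_j\leq D$ is at most $C\log(2h)$, where $C$
depends only on $D$ and $d_1$.
\end{cor}

\begin{proof}
The subgroup of $\Gamma_1$ preserving parity in $T_1$ is torsion-free and has at
most $2h$ vertex orbits. A ball of radius $r=\lceil\log_2(2h)\rceil$ has more
than $2h$ vertices, so this subgroup contains some $\beta\neq1$ with
$\|\beta\|\leq2r$. Set $\gamma=\beta^{D!}$. If $j\neq1$ and $d_j\leq D$, then
$\gamma$ fixes every neighbor of $o_j$. By Lemma~\ref{lem:structure}, it does
not fix all of $T_j$. Hence $T_j^\gamma$ is not regular, and $j$ is singular for
$\gamma$. Now apply Proposition~\ref{prop:product} with $S=\{1\}$.
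\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
Part (a) follows from Corollary~\ref{cor:bounded}. For (b), generate $\Gamma_1$
by the $d_1$ elements that send $o_1$ to a neighbor, and fix $j\neq1$. By
Lemma~\ref{lem:structure}(a) for $\Gamma_{1j}$, the group $\Gamma_1$ is
transitive on the sphere $\Omega$ of radius $3$ about $o_j$. A unit vector of
mean zero on $\Omega$ changes by at least $(\#\Omega)^{-1/2}$ along some path of
length at most $\#\Omega$ in the Schreier graph. Hence
\[
    \lambda(\Omega)\geq\frac1{2d(\#\Omega)^2}\geq\frac1{2d^7}.
\]
Let $\gamma$ be a random word of length $\ell=\lceil2d^7\log(2d^3)\rceil$. Then
$\bE\fix_\Omega(\gamma)\leq3/2$ by \eqref{eq:mixing}.

Let $f$ be the number of neighbors of $o_j$ fixed by $\gamma$. Then $f(f-1)^2$
counts the fixed triples $(v,v',v'')$ of neighbors with $v',v''\neq v$. There
are at least two orbits of such triples, so $\bE f(f-1)^2\geq2$. If $j$ is not
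singular for $\gamma$, then $T_j^\gamma$ is $f$-regular and
$\fix_\Omega(\gamma)=f(f-1)^2$. Since $f(f-1)^2\leq d^3$, the index $j$ is
singular with probability at least $1/(2d^3)$. Summing over $j$ and using
Proposition~\ref{prop:product}, we obtain $n-1\leq2d^3\ell\log_2(d+1)$.
\end{proof}

\section{Expansion of finite covers}\label{sec:gap}

The words in the last proof have length a large power of the valency. For
Theorem~\ref{thm:main}, we need an arbitrarily small power. The goal of this
section is the following estimate.

\begin{prop}\label{prop:gap}
Let $\Delta$ be an admissible lattice of rank $3$ that preserves parity in each
factor, with a fixed finite symmetric generating set. For every $\alpha>0$ there
exists $c>0$ such that
\[
    \lambda(\Omega)\geq c\,(\#\Omega)^{-\alpha}
\]
for every nonempty finite $\Delta$-set $\Omega$.
\end{prop}

For higher rank lattices in semisimple groups, a uniform gap is now known
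\cite{BDGG}, but we cannot assume that $\Delta$ is linear. For Cayley graphs of
finite quotients, Proposition~\ref{prop:gap} follows from the work of Breuillard
and Tointon. This does not suffice either, since the permutation group induced
on $\Omega$ may have order $(\#\Omega)!$. We will apply their result to the
action of a vertex stabilizer on balls in one of the trees, in the following
form.

\begin{thm}[{\cite[Corollary 1.7]{BT}}]\label{thm:BT}
Let $\Lambda$ be a group with a fixed finite generating set. Suppose that no
subgroup of finite index surjects onto $\bZ$. Then the finite quotients $Q$ of
$\Lambda$ have diameter $(\#Q)^{o(1)}$ as $\#Q\to\infty$.
\end{thm}

The cited statement bounds the Cheeger constant below by $(\#Q)^{-o(1)}$, which
gives this bound on the diameter.

Suppose that Proposition~\ref{prop:gap} fails. Then there are transitive
$\Delta$-sets $\Omega$ of arbitrarily large size $N$ with
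\[
    \lambda(\Omega)\leq\eps,\qquad\text{where }\eps=N^{-\alpha}.
\]
Throughout this section, $N$ is large, and $C,c$ denote positive constants
independent of $\Omega$. We will label the edges of one tree in a way that
breaks its local symmetry, but is almost equivariant for a vertex stabilizer.
This will show that $\Omega$ carries more information than its size allows.

\subsection{An almost harmonic flow}

Let $T=T_1\times T_2\times T_3$ and $X=\Delta\backslash(\Omega\times T)$. The
group $\Delta$ acts freely on the cells of $T$, so $X$ is a connected cube
complex with $O(N)$ vertices. A function $f$ on the vertices or directed edges
of $X$ is the same as a family $(f_x)_{x\in\Omega}$ of functions on $T$ with
$f_{\gamma x}(\gamma\sigma)=f_x(\sigma)$.

Let $\psi$ be an eigenfunction on $\Omega$ with eigenvalue $1-\lambda(\Omega)$.
For representatives $r$ of the vertex orbits in $T$, set
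$f_x(\gamma r)=\psi(\gamma^{-1}x)$. This function has mean zero and Rayleigh
quotient at most $C\eps$ on the $1$-skeleton of $X$.

Let $D_i$ be the coboundary operator in direction $i$. The Laplacians
$L_i=D_i^*D_i$ commute. We may therefore replace $f$ by a joint eigenfunction,
orthogonal to the constants, whose eigenvalues satisfy
$0<\eps_1+\eps_2+\eps_3\leq C\eps$. Relabel the factors so that $\eps_1>0$. We
call direction $1$ \emph{horizontal} and the other two \emph{vertical}, and put
$d=d_1$. For $j=2,3$, we have
\[
    \|D_1f\|^2=\eps_1\|f\|^2,\qquad
    \|L_1f\|^2=\eps_1^2\|f\|^2,\qquad
    \|D_jD_1f\|^2=\eps_1\eps_j\|f\|^2.
\]
Thus the horizontal gradient is almost invariant in the vertical directions, as
in Shalom's analysis of cocycles on products \cite{Sha}.

For a directed horizontal edge $e$ with origin $e^-$ and terminus $e^+$, let
$F(e)=f(e^+)-f(e^-)$. Scale $f$ so that $\sum_eF(e)^2=1$. Write $e\parallel e'$
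if $e$ and $e'$ are opposite sides of a square, directed in the same way. Then
\begin{equation}\label{eq:flow}
    \sum_w\Big(\sum_{e^-=w}F(e)\Big)^2\leq C\eps,\qquad
    \sum_{e\parallel e'}(F(e)-F(e'))^2\leq C\eps.
\end{equation}

The function $F$ may be concentrated on a small part of $X$, so we spread out
its mass. Let $P$ be the simple random walk operator in the horizontal
direction, and set
\[
    \varphi(w)=\sum_{e^-=w}F(e)^2,\qquad \delta=\eps^{1/8},\qquad
    u=\delta\sum_{t\geq0}(1-\delta)^tP^t\varphi.
\]
Then $u$ is a probability measure on the vertices of $X$, and
\begin{equation}\label{eq:resolvent}
    u=\delta\varphi+(1-\delta)Pu.
\end{equation}
In particular,
\begin{equation}\label{eq:harnack}
    \delta F(e)^2\leq u(e^-),\qquad u(e^+)\leq2d\,u(e^-).
\end{equation}

\begin{lem}\label{lem:variation}
The sum of $|u(w)-u(w')|$ over the vertical edges $ww'$ of $X$ is at most
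$C\eps^{1/2}$. The sum over the horizontal edges is at most
$C(\delta\log N)^{1/2}$.
\end{lem}

\begin{proof}
For $j=2,3$, the Cauchy--Schwarz inequality and \eqref{eq:flow} give
$\|D_j\varphi\|_1\leq C\eps^{1/2}$. Horizontal averaging commutes with $D_j$ and
does not increase $\ell^1$-norms. This proves the first claim.

Let $H$ denote Shannon entropy. By concavity and \eqref{eq:resolvent}, we have
$H(u)\geq(1-\delta)H(Pu)$, so $H(Pu)-H(u)\leq C\delta\log N$. The left side is
the relative entropy of the probability measure $e\mapsto u(e^+)/d$ with respect
to $e\mapsto Pu(e^-)/d$. Pinsker's inequality gives
\[
    \sum_e|u(e^+)-Pu(e^-)|\leq C(\delta\log N)^{1/2}.
\]
Finally, $\|u-Pu\|_1\leq2\delta$ by \eqref{eq:resolvent}.
\end{proof}

\subsection{Labels}

The \emph{label} of a directed horizontal edge $e$ is
\[
    a(e)=\left(\frac{u(e^+)}{\delta\,u(e^-)},\
    \frac{F(e)}{\sqrt{u(e^-)}}\right)\in\bR^2,
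\]
with $a(e)=0$ if $u(e^-)=0$. We use the maximum norm on $\bR^2$.

\begin{lem}\label{lem:stable}
For all vertices $w$ outside a set of $u$-measure at most $C\eps^{1/4}$, we have
$|a(e)-a(e')|\leq C\eps^{1/8}$ whenever $e^-=w$ and $e\parallel e'$.
\end{lem}

\begin{proof}
For $g\geq0$, the set $\{w:g(w)>\theta u(w)\}$ has $u$-measure at most
$\|g\|_1/\theta$. By Lemma~\ref{lem:variation} and \eqref{eq:flow}, we may
therefore assume that $u(w)>0$ and that all the pairs in question satisfy
\[
    |u(e^\pm)-u(e'^\pm)|\leq\eps^{1/4}u(w),\qquad
    |F(e)-F(e')|\leq\eps^{1/4}\sqrt{u(w)}.
\]
Together with \eqref{eq:harnack}, this gives
$|a(e)-a(e')|\leq C\eps^{1/4}/\delta$.
\end{proof}

By the parity of a vertex of $X$, we mean the parity of its first coordinate.

\begin{lem}\label{lem:break}
For each parity, there is a set of vertices $w$ of that parity, of $u$-measure
at least $c$, such that two of the edges with origin $w$ have labels differing
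by at least $c$.
\end{lem}

\begin{proof}
Distances in this proof are horizontal. Call a vertex $v$ \emph{good} if
$u(v)>0$ and every $w$ within distance $3$ of $v$ satisfies
\[
    \frac{u(v)}2\leq u(w)\leq2u(v),\qquad
    \Big(\sum_{e^-=w}F(e)\Big)^2\leq\frac{u(v)}{16d}.
\]
By Lemma~\ref{lem:variation} and \eqref{eq:flow}, the good vertices have
$u$-measure $1-o(1)$. It suffices to find a suitable $w$ of each parity within
distance $3$ of every good $v$, since each $w$ then serves boundedly many $v$.

Suppose first that $\varphi(w)\geq u(w)/2$ for some $w$ within distance $2$ of
$v$. Then some edge $e$ with origin $w$ satisfies
\[
    |F(e)|\geq b,\qquad\text{where }b=\sqrt{u(v)/(4d)}.
\]
At each endpoint of $e$, the function $F$ takes a value of absolute value at
least $b$ on an outgoing edge, while its mean over the outgoing edges has
absolute value at most $b/2$. So, at both endpoints, two labels differ by at
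least $1/(4\sqrt{2d})$ in the second coordinate.

Otherwise, \eqref{eq:resolvent} gives $Pu\geq(1+\delta/2)u$ within distance $2$
of $v$. Hence $P^2u(v')\geq(1+\delta)u(v')$ whenever $v'$ is $v$ or a neighbor
of $v$. For each such $v'$, there is a path $v',w,v''$ with
$u(v'')\geq(1+\delta)u(v')$. The labels of the edges from $w$ to $v'$ and to
$v''$ differ by at least $u(v')/u(w)\geq1/4$ in the first coordinate. As $v'$
varies, both parities of $w$ occur.
\end{proof}

We now transfer these statements to $\Omega$. Identify $T_1$ with
$T_1\times\{o_2\}\times\{o_3\}$, so that $a_x(e)$ is defined for $x\in\Omega$
and directed edges $e$ of $T_1$. For such an edge, $\gamma e$ denotes its image
under the action on $T_1$. Let $\Lambda$ be the stabilizer of $o_1$ in $\Delta$,
with a fixed finite generating set. Set
\[
    \tau=\eps^{1/20},\qquad R=\tau^{-1/4}.
\]

\begin{lem}\label{lem:labels}
There are a probability measure $\mu$ on $\Omega$ and a constant
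$\kappa\in(0,1)$, the latter independent of $\Omega$, such that the following
holds for all edges $e,e'$ of $T_1$ with a common origin within distance $R$ of
$o_1$.
\begin{enumerate}[label=(\alph*)]
    \item If $e\neq e'$, then
    $\mu\{x:|a_x(e)-a_x(e')|\geq\kappa\}\geq\kappa$.
    \item If $\gamma\in\Lambda$ has word length at most $R$, then
    \[
        \mu\{x:|a_{\gamma x}(\gamma e)-a_x(e)|\geq\kappa/2\}\leq C\tau^{1/2}.
    \]
\end{enumerate}
\end{lem}

\begin{proof}
The bounds in Lemmas~\ref{lem:variation} and~\ref{lem:stable} are at most
$\tau$. For a vertex $w$ of $T$, define a measure on $\Omega$ by
$\mu_w(x)=u_x(w)$. Then
\begin{equation}\label{eq:lipschitz}
    \|\mu_w-\mu_{w'}\|_1\leq\tau\dist(w,w').
\end{equation}
The masses of $\mu_r$ over the orbit representatives $r$ sum to $1$. So the
measure $\mu_o$ at the base vertex has mass at least $c$. Let $\mu$ be its
normalization.

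Let $e$ be a horizontal edge of $T$, and let $e^*$ be an edge with the same
projection to $T_1$, at vertical distance at most $CR$ from $e$. Applying
Lemma~\ref{lem:stable} and \eqref{eq:lipschitz} at each step of a vertical path
gives
\begin{equation}\label{eq:chain}
    \mu_{e^-}\{x:|a_x(e)-a_x(e^*)|>CR\tau\}\leq CR^2\tau=C\tau^{1/2}.
\end{equation}
Note that $R\tau\to0$.

A \emph{corner} is an ordered pair of distinct horizontal edges of $T$ with a
common origin. There are finitely many $\Delta$-orbits of corners. By
Lemma~\ref{lem:break}, for each parity some corner $(e,e')$ satisfies
\begin{equation}\label{eq:corner}
    \mu_{e^-}\{x:|a_x(e)-a_x(e')|\geq c\}\geq c,
\end{equation}
and this property is $\Delta$-invariant. By Proposition~\ref{prop:BM}, the group
$\Delta$ is transitive on the projections to $T_1$ of the corners of a given
parity. Therefore, every orbit of corners of that parity contains a corner with
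the same projection as $(e,e')$, at bounded vertical distance from it. By
\eqref{eq:lipschitz} and \eqref{eq:chain}, every corner satisfies
\eqref{eq:corner} with a smaller $c$. One more application of
\eqref{eq:lipschitz} gives (a).

For (b), we have $a_{\gamma x}(\gamma e)=a_x(e^*)$, where
$e^*=e\times\{\gamma^{-1}o_2\}\times\{\gamma^{-1}o_3\}$. The claim follows from
\eqref{eq:chain} and \eqref{eq:lipschitz}.
\end{proof}

\subsection{Counting automorphisms of a ball}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $Q_r$ be the group induced by $\Lambda$ on the ball of radius $r$ about
$o_1$. It is transitive on the sphere, so $\#Q_r\geq2^r$. There are fewer than
$d^2$ vertices at distance $2$ from $o_1$, and their stabilizers in $\Delta$ are
conjugate to $\Lambda$. Restricting to the balls of radius $r$ about these
vertices gives
\begin{equation}\label{eq:jump}
    \#Q_{r+2}\leq\#Q_2\cdot(\#Q_r)^{d^2}.
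\end{equation}

Fix an integer $k$, independent of $\Omega$, such that $\eta=d^2(1-\kappa)^k$
satisfies $3\eta\log_2d\leq1/2$. Let $r$ be minimal with $\#Q_r\geq N^{3k}$, and
put $Q=Q_r$. By \eqref{eq:jump}, we have $\#Q\leq N^C$, and hence
$r\leq C\log N\leq R$. By Lemma~\ref{lem:structure}, Theorem~\ref{thm:BT}
applies to $\Lambda=\Delta_{\{2,3\}}$. Since $R$ is a fixed positive power of
$N$, we can choose a set $W\subseteq\Lambda$ of elements of length at most $R$
that maps bijectively onto $Q$.

Choose edges $e_1,\dots,e_s$ of the ball, directed away from $o_1$, as follows.
If the pointwise stabilizer of $e_1,\dots,e_{i-1}$ in $Q$ is nontrivial, let
$e_i$ be an edge moved by it that is as close as possible to $o_1$. Then this
stabilizer fixes $e_i^-$. The process stops with $s\leq\log_2\#Q$, and an
element of $Q$ is determined by the images of $e_1,\dots,e_s$.

Let $\bx=(x_1,\dots,x_k)\in\Omega^k$ have law $\mu^k$. Call an index $i$
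\emph{separated} if, for any two distinct edges $e,e'$ with origin $e_i^-$,
there is some $t$ with $|a_{x_t}(e)-a_{x_t}(e')|\geq\kappa$. Call $\gamma\in W$
\emph{accurate} if
\[
    |a_{\gamma x_t}(\gamma e)-a_{x_t}(e)|<\kappa/2
\]
for all $t$ and all edges $e$ whose origin is one of $e_1^-,\dots,e_s^-$. By
Lemma~\ref{lem:labels}, each index fails to be separated with probability at
most $\eta$. Each $\gamma$ fails to be accurate with probability at most
$C\tau^{1/2}\log N=o(1)$. By Markov's inequality, we can fix $\bx$ so that at
most $3\eta s$ indices are not separated and at least half of $W$ is accurate.

Let $\gamma,\gamma'\in W$ be accurate with $\gamma\bx=\gamma'\bx$. Suppose that
they agree on $e_1,\dots,e_{i-1}$. Then they agree on $e_i^-$, so
$\gamma e_i=\gamma'e$ for some edge $e$ with origin $e_i^-$. For every $t$, we
have $a_{\gamma x_t}(\gamma e_i)=a_{\gamma'x_t}(\gamma'e)$, and accuracy gives
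\[
    |a_{x_t}(e_i)-a_{x_t}(e)|<\kappa.
\]
If $i$ is separated, this forces $e=e_i$.

Thus, given $\gamma\bx$ and the images of $e_1,\dots,e_{i-1}$ under an accurate
$\gamma$, there is at most one possibility for $\gamma e_i$ when $i$ is
separated, and there are at most $d$ otherwise. It follows that
\[
    \frac{\#Q}2\leq N^kd^{3\eta s}\leq N^k2^{s/2}\leq N^k(\#Q)^{1/2}.
\]
Hence $\#Q\leq4N^{2k}$, which contradicts $\#Q\geq N^{3k}$ for large $N$.
\end{proof}

\section{Local actions}\label{sec:local}

In this section, we show that most local actions of an admissible lattice are
essentially linear of bounded dimension. Call a finite group \emph{small} if its
commutator subgroup embeds in $\GL_9$ over some field.

\subsection{Blocks in point stabilizers}

\begin{lem}\label{lem:CFSG}
There are absolute constants $d_0$ and $C_0$ with the following property. Let
$F$ be a $2$-transitive group on a finite set $L$ with $\#L\geq d_0$, let $F^+$
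be a $2$-transitive normal subgroup, and let $v\in L$. If $F$ is not small, then
$L\setminus\{v\}$ has an $F_v$-invariant partition into at least two blocks such
that $F_v^+$ has at most $C_0$ orbits on ordered triples of blocks.
\end{lem}

\begin{proof}
We use the classification of finite $2$-transitive groups; see
\cite[Sections 7.3 and 7.4]{Cam} and \cite[Appendix 1]{Lie}. Choose $d_0$ so as
to exclude the finitely many sporadic cases.

Suppose that $F$ is almost simple, so that $F^+$ contains the socle. If the
socle is $\PSL_2(q)$, $\PSU_3(q)$, ${}^2B_2(q)$, or ${}^2G_2(q)$, then $[F,F]$
embeds in $\PGL_2$, $\PGL_3$, $\GL_4$, or $\GL_7$, respectively. So $F$ is
small. Three families remain.
\begin{enumerate}
    \item The socle is $\Alt(L)$. Take the blocks to be points.
    \item The socle is $\Sp_{2k}(2)$, acting on the quadratic forms of one type.
    Its point stabilizer is an orthogonal group over $\bF_2$, acting on the
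    nonzero singular vectors. Take the blocks to be points. Witt's theorem
    bounds the number of orbits on triples.
    \item The socle is $\PSL_k(q)$ with $k\geq3$, acting on projective space.
    Take the blocks to be the lines through $v$, with $v$ removed. The group
    induced on the blocks by $F_v^+$ contains $\PSL_{k-1}(q)$, which has
    boundedly many orbits on triples of points.
\end{enumerate}

Now suppose that $F$ is affine. Then $L=\bF_q^k$, $v=0$, and
$F_v\leq\Gamma\mathrm{L}_k(q)$. Moreover, either $k=1$, or $F_v$ has a normal
subgroup $H$ equal to $\SL_k(q)$, to $\Sp_k(q)$, or to $G_2(q)$ with $k=6$. If
$k\leq8$, then $[F,F]\leq\mathrm{AGL}_k(q)$ and $F$ is small. So $k\geq9$, and
$H$ is one of the quasisimple groups $\SL_k(q)$ and $\Sp_k(q)$.

The normal subgroup $F_v^+$ either contains $H$ or centralizes it. In the second
case it preserves the center of each transvection in $H$, hence every
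$\bF_q$-line, contrary to its transitivity on $L\setminus\{0\}$. Thus
$H\leq F_v^+$. Take the blocks to be the punctured $\bF_q$-lines. For $\SL_k(q)$
we conclude as in (3). For $\Sp_k(q)$, Witt's theorem shows that the orbit of a
triple of lines is determined by its linear dependencies, its orthogonality
relations, and at most one square class in $\bF_q^\times$.
\end{proof}

\subsection{Singular directions of a random word}

Let $\Gamma$ be admissible of rank $n\geq4$, with at most $h$ vertex orbits. The
\emph{base} of $\Gamma$ is the subgroup $\Delta\leq\Gamma_{\{1,2,3\}}$ that
preserves parity in $T_1$, $T_2$, and $T_3$, together with its action on these
trees. By Lemma~\ref{lem:structure}, Proposition~\ref{prop:gap} applies to
$\Delta$.

For $j\geq4$, let $F_j$ and $F_j^+$ be the permutation groups induced on the
neighbors of $o_j$ by its stabilizers in $G_j$ and $M_j$. Both are
$2$-transitive, and $F_j^+$ is normal in $F_j$. The group $\Delta$ is the
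stabilizer of $o_j$ in a finite index subgroup of $\Gamma_{\{1,2,3,j\}}$. So
Lemma~\ref{lem:structure}(a) shows that
\begin{equation}\label{eq:dense}
    \text{the closure of $\Delta$ in $\Aut(T_j)$ contains the stabilizer of
    $o_j$ in $M_j$.}
\end{equation}

\begin{prop}\label{prop:local}
For every $\alpha>0$ there exists $C=C(\Delta,h,\alpha)$ such that, for all
$x\geq1$,
\[
    \#\{j\geq4: d_j\leq x\text{ and $F_j$ is not small}\}\leq Cx^\alpha.
\]
\end{prop}

\begin{proof}
We may assume that $x$ is large in terms of $\Delta$ and $\alpha$. By
Corollary~\ref{cor:bounded}, we may discard the indices with $d_j<d_0$. We also
discard those for which $G_j$ is not vertex-transitive, of which there are at
most $\log_2h$.

Let $\gamma\in\Delta$ be a random word of length $\lceil x^\alpha\rceil$. By
Proposition~\ref{prop:product}, at most $Cx^\alpha$ indices are singular for
$\gamma$. It therefore suffices to show that each remaining index $j$ is
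singular with probability bounded below by an absolute positive constant. In the
rest of the proof, $C,c$ and the implied constants are absolute.

By \eqref{eq:mixing} and Proposition~\ref{prop:gap} with exponent $\alpha/8$,
every $\Delta$-set $\Omega$ with $\#\Omega\leq x^4$ satisfies
\begin{equation}\label{eq:moments}
    0\leq\bE\fix_\Omega(\gamma)-\#(\Delta\backslash\Omega)\leq\eta,
\end{equation}
where $\eta\to0$ as $x\to\infty$, at a rate depending only on $\Delta$ and
$\alpha$.

Fix $j$ and write $o=o_j$. The group $G_j$ is transitive on directed edges. So
Lemma~\ref{lem:CFSG} assigns to each directed edge $(w,v)$ a partition of the
neighbors of $w$ other than $v$, in a $G_j$-equivariant way. If $\gamma$ fixes
$w$ and $v$, let $b(w,v)$ be the number of these blocks that $\gamma$ preserves.

If $\gamma$ fixes $w$ and at least two of its neighbors, then $b(w,v)\geq1$ for
every fixed neighbor $v$. Thus, the condition $b(w,v)\geq1$ depends only on $w$.
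It is also invariant under $Z(\gamma)$. We conclude that
\begin{equation}\label{eq:mismatch}
    \text{if exactly one of $b(o,v)$ and $b(v,o)$ is zero, then $j$ is singular
    for $\gamma$.}
\end{equation}

Write $b=b(o,v)$ and $b'=b(v,o)$. For a function $g$ of the pair $(b,b')$, set
\[
    \nu(g)=\bE\sum_{v}g(b,b'),
\]
where $v$ runs over the neighbors of $o$ fixed by $\gamma$. Then
$\nu(b^rb'^{\,s})$ is the expected number of fixed tuples consisting of a
neighbor $v$, a sequence of $r$ blocks for $(o,v)$, and a sequence of $s$ blocks
for $(v,o)$. For $r+s\leq3$, there are at most $x^4$ such tuples. By
\eqref{eq:dense}, the group $\Delta$ is transitive on the non-backtracking paths
of length $3$ whose second vertex is $o$. Hence \eqref{eq:moments} and
Lemma~\ref{lem:CFSG} give
\[
    \nu(1),\ \nu(b),\ \nu(b'),\ \nu(bb')=1+O(\eta),\qquad
    \nu(b'^{\,2})\geq2,\qquad \nu(b^3),\ \nu(b'^{\,3})\leq C.
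\]

Let $p=\nu(\mathbf 1_{b'=0})$, and write $t_+=\max(t,0)$. Since
$\nu(b'-1)=O(\eta)$, we have
\[
    \nu((b'-1)_+)=p+O(\eta),\qquad \nu(|b'-1|)=2p+O(\eta).
\]
By the Cauchy--Schwarz inequality,
\[
    1-O(\eta)\leq\nu\big((b'-1)^2\big)^2\leq\nu(|b'-1|)\,\nu(|b'-1|^3).
\]
Thus $p\geq c$. Similarly, $\nu(b(b'-1))=O(\eta)$ gives
\[
    \nu(b(b'-1)_+)=\nu(b\,\mathbf 1_{b'=0})+O(\eta).
\]
Let $E$ be the event that exactly one of $b$ and $b'$ is zero. Since
$(b'-1)_+\leq b(b'-1)_++b'\,\mathbf 1_{b=0}$, we obtain
\[
    p-O(\eta)\leq\nu\big((b+b')\mathbf 1_E\big)
    \leq\nu\big((b+b')^2\big)^{1/2}\,\nu(\mathbf 1_E)^{1/2}.
\]
Hence $\nu(\mathbf 1_E)\geq c$.

Finally, let $f$ be the number of neighbors of $o$ fixed by $\gamma$. By
$2$-transitivity and \eqref{eq:moments}, we have $\bE f^2\leq3$. Now
\eqref{eq:mismatch} gives
\[
    c\leq\nu(\mathbf 1_E)\leq\bE\big(f\,\mathbf 1_{j\text{ is singular}}\big)
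    \leq\big(3\,\bP(j\text{ is singular})\big)^{1/2}.\qedhere
\]
\end{proof}

\section{Arithmeticity}\label{sec:arith}

\subsection{Linear lattices}

We call an admissible lattice $\Gamma$ \emph{arithmetic of type $(K,\bG)$} if
the following holds. The field $K$ is global, and $\bG$ is a simply connected,
absolutely almost simple $K$-group that is anisotropic at the archimedean
places. There are distinct finite places $v_1,\dots,v_n$ and identifications of
$T_i$ with the Bruhat--Tits building of $\bG(K_{v_i})$, under which $\Gamma$ is
commensurable with the image of a $\{v_1,\dots,v_n\}$-arithmetic subgroup of
$\bG(K)$.

The next proposition is a version of the alternatives in \cite{BMZ,Mon05}, and
follows the same strategy. We include the argument because we need it in every
characteristic. We use the following results.
\begin{enumerate}[label=(R\arabic*)]
    \item A finitely generated Zariski dense subgroup of a connected adjoint
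    absolutely simple group has a Zariski dense representation into such a group
    over a global field \cite[Theorem 4.1]{LL}.
    \item Let $\Gamma$ be a cocompact lattice with dense projections in a
    product of at least two $\sigma$-compact locally compact groups. A Zariski
    dense unbounded representation of $\Gamma$ into a connected adjoint simple
    group over a local field extends continuously to the product, and factors
    through one factor \cite[Corollary 4 and the remarks after it]{Mon06}.
    \item Let $G$ be a closed boundary-$2$-transitive group with a faithful
    continuous representation over a non-archimedean local field. Then
    $G^{(\infty)}\cong\bH(k)/Z$, where $\bH$ is a simply connected, absolutely
    almost simple isotropic group over a local field $k$ and $Z$ is the center.
    Moreover, $G/G^{(\infty)}$ has an open abelian subgroup. This is
    \cite[Theorem 1.1, Corollary 1.4]{CS}, combined with
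    Proposition~\ref{prop:BM}.
    \item An irreducible cocompact lattice in a product of at least two groups
    $\bH(k)$ as in (R3) is $S$-arithmetic \cite[Chapter IX]{Mar91}, \cite{Ven}.
    Its abstract commensurability class determines the pair $(K,\bG)$ up to
    isomorphism, by superrigidity \cite[Chapter VIII, Theorem C]{Mar91}.
\end{enumerate}

\begin{prop}\label{prop:linear}
Let $\Gamma$ be admissible, and let $\#S\geq2$. Suppose that a finite index
subgroup of $\Gamma_S$ has a finite-dimensional representation with infinite
image over some field. Then $\Gamma$ is arithmetic.
\end{prop}

\begin{proof}
First suppose that $S=\{1,\dots,n\}$. By Lemma~\ref{lem:structure}, passing to a
finite index subgroup preserves admissibility and does not change the groups
$M_i$. Also, every representation with infinite image is faithful. Since
$\Gamma$ contains non-abelian free groups, we may assume that its Zariski
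closure is connected and has an adjoint absolutely simple quotient. By (R1), we
obtain a faithful Zariski dense representation $\rho:\Gamma\to\bH(K')$ over a
global field $K'$.

Let $V$ be the finite set of places at which $\rho(\Gamma)$ is unbounded. A
subgroup of $\rho(\Gamma)$ that is bounded at every $v\in V$ is bounded in the
adelic group, and so is finite. By (R2), for each $v\in V$ the map $\rho$
factors through a continuous homomorphism
\[
    G_{i(v)}\to\bH(K'_v).
\]
This homomorphism has unbounded image, so it is injective by
Proposition~\ref{prop:BM}. The place $v$ is non-archimedean, since $G_{i(v)}$
has infinite profinite subgroups. Every index $i$ is of the form $i(v)$, for
otherwise the infinite group $\Gamma_i$ would be bounded at every $v\in V$.

Thus (R3) applies to each $G_i$. The compact group $G_i/M_i$ is virtually
abelian, so $\Gamma$ has finite image in it. Hence a finite index subgroup of
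$\Gamma$ is an irreducible cocompact lattice in $\prod_iM_i$, and it is
$S$-arithmetic by (R4). Each $M_i$ acts properly and cocompactly on a tree, so
it has rank one. Both $T_i$ and the Bruhat--Tits tree are recovered from $M_i$
in the same way: the vertices are the maximal compact subgroups, and two are
adjacent when their intersection is a maximal subgroup of each. This completes
the first case.

For general $S$, apply the first case to $\Gamma_S$, and fix $i\in S$. We find
that $M_i$ is linear and that a finite index subgroup of $\Gamma_S$ projects
into $M_i$. The preimage of $M_i$ in $\Gamma$ is then a nontrivial normal
subgroup. It has finite index and is linear, so the first case applies to
$\Gamma$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $h,d,A$. Then there are admissible
lattices $\Gamma^{[k]}$ that are not quaternionic and satisfy the hypotheses
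with $m=m_k\to\infty$. The base of $\Gamma^{[k]}$ is the fundamental group of a
cube complex with at most $8h$ vertices and with valencies at most $d$. There
are finitely many such complexes. So we may assume that all the $\Gamma^{[k]}$
have the same base $\Delta$.

Apply Proposition~\ref{prop:local} with $x=m_k^A$ and $\alpha=1/(2A)$. It shows
that $F_j$ is small for all but $O(m_k^{1/2})$ of the indices $4\leq j\leq m_k$.
By Corollary~\ref{cor:bounded}, we can choose such an index $j_k$ for each large
$k$, with $d_{j_k}\to\infty$.

The commutator subgroup $\Delta'$ has finite index in $\Delta$ and maps into
$[F_{j_k},F_{j_k}]$. We thus obtain homomorphisms
\[
    \rho_k:\Delta'\to\GL_9(E_k)
\]
for certain fields $E_k$. The orders of their images tend to infinity, since
$\Delta$ is transitive on the neighbors of $o_{j_k}$.

Let $\rho:\Delta'\to\GL_9(E)$ be the ultraproduct of the $\rho_k$ along a
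non-principal ultrafilter. If $\ker\rho$ had finite index, it would be finitely
generated. It would then lie in $\ker\rho_k$ for infinitely many $k$, which is
impossible. So $\rho$ has infinite image. By Proposition~\ref{prop:linear}, each
$\Gamma^{[k]}$ is arithmetic.

The base $\Delta$ is arithmetic of the same type as $\Gamma^{[k]}$. By (R4), we
may take this type $(K,\bG)$ to be independent of $k$. At all but finitely many
places, $\bG$ is quasi-split and splits over an unramified extension. For large
$k$, one of the places attached to $\Gamma^{[k]}$ has this property. Since $\bG$
has rank one there, it is $\SL_2$ or an unramified $\SU_3$ at that place. The
tree of the latter has valencies $q+1$ and $q^3+1$, whereas our trees are
regular.

Therefore $\bG$ has type $A_1$, so $\bG=\SL_1(B)$ for a quaternion algebra
$B/K$. Cocompactness implies that $B$ is a division algebra. If $K$ is a number
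field, then $B$ is totally definite, because $\bG$ is anisotropic at the
archimedean places. Hence $\Gamma^{[k]}$ is quaternionic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
The divergence of the series gives arbitrarily large $x$ such that more than
$x^{s/2}$ of the valencies are at most $x$. Hence there are arbitrarily large
$m$ such that $m$ of the valencies are at most $m^{2/s}$. After reordering the
factors, Theorem~\ref{thm:main} applies to $\Gamma^{(n)}$ for all large $n$,
with $h=1$, $d=\max(d_1,d_2,d_3)$, and $A=\max(1,2/s)$. The stabilizer of a
vertex of one factor in a quaternionic lattice is quaternionic on the remaining
factors, so the conclusion holds for every $n$.
\end{proof}

\begin{rmk}
Polynomial growth of the valencies is needed only because of the rate in
Proposition~\ref{prop:gap}. If the base $\Delta$ has property $(\tau)$, then
words of length $O(\log x)$ suffice in Proposition~\ref{prop:local}. For
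lattices with such a base, the hypothesis $d_m\leq m^A$ can be replaced by
$d_m\leq e^{cm}$, with $c>0$ depending on $\Delta$ and $h$.
\end{rmk}

\end{document}
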